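\documentclass[12pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=black]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\vol}{\operatorname{vol}}
\newcommand{\PSH}{\operatorname{PSH}}
\newcommand{\MA}{\operatorname{MA}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\ddc}{dd^c}

\title{Hypersurfaces through random points, and applications to Calabi--Yau metrics and multivariate interpolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $L$ be a big line bundle on a normal projective variety, and let $\nu$ be any non-pluripolar probability measure. We prove that the divisor in $|kL|$ through $\dim|kL|$ independent $\nu$-distributed points, divided by $k$, converges almost surely to the solution of the complex Monge--Amp\`ere equation with right-hand side $\nu$. Averaging over the points proves Berman's conjectural formula for the solution of the Calabi--Yau equation.

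Using an effective form of Demailly--Koll\'ar continuity, we then obtain a Kalm\'ar--Walsh theorem for random nodes in $\mathbb C^n$. In particular, on a compact set with H\"older continuous extremal function, almost every sequence drawn from the equilibrium measure has subexponential Lebesgue constants. Finally, iterating the construction on a K-stable log Fano pair produces its K\"ahler--Einstein metric.
\end{abstract}

\tableofcontents

\section{Introduction}

\paragraph{Background.}
Let $L$ be an ample line bundle on a projective manifold $X$ of dimension $n$, with a smooth Hermitian metric $|\cdot|$ of curvature $\theta$. For every volume form $\nu$ of unit mass, Yau \cite{Yau78} solved the equation
\begin{equation}\label{eq:CY}
\MA(\varphi):=\frac{(\theta+\ddc\varphi)^n}{\vol(L)}=\nu,\qquad \theta+\ddc\varphi\geq0,
\end{equation}
where $\ddc=i\partial\bar\partial/2\pi$. On a curve the equation is linear, and $\varphi$ is an integral of the Green function against $\nu$.

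Berman proposed an analogue of Green's formula in all dimensions. Put $N=N_k:=h^0(X,kL)$, choose a basis $\sigma_1,\dots,\sigma_N$ of $H^0(X,kL)$, and write $\det S_k(x_1,\dots,x_N):=\det(\sigma_i(x_j))$. He conjectured \cite[Section~6]{Ber17} that, up to additive constants, the functions
\begin{equation}\label{eq:Berman}
\psi_k(x):=\frac1k\int_{X^{N-1}}\log|\det S_k(x_1,\dots,x_{N-1},x)|^2\,d\nu(x_1)\cdots d\nu(x_{N-1})
\end{equation}
converge to $\varphi$ in $L^1$. He verified this on curves. In general he obtained $\varphi$ as a double limit, in which the points repel each other at an inverse temperature that is sent to zero after $k\to\infty$. In higher dimensions, the conjecture itself has been established in the literature only conditionally: it follows from the existence of a mean energy \cite[Problem~4.10]{Ber17}, or from a zero-free hypothesis on partition functions \cite[Section~3]{Ber21}.

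The difficulty is a familiar one in approximation theory. When $n\ge2$, a well distributed configuration can lie on a hypersurface of degree $k$. The distribution of the points therefore gives no lower bound for $|\det S_k|$. For the same reason, the Kalm\'ar--Walsh theorem \cite{Wal69}, which characterizes good interpolation nodes in $\mathbb C$ by their distribution, fails in $\mathbb C^n$; see the survey \cite{BBCL12}.

In this article we show that independent random points avoid this degeneracy. We prove Berman's conjecture in a much stronger form, with no averaging and no regularity assumption, and we recover the Kalm\'ar--Walsh picture for random nodes.

\paragraph{Equidistribution of hypersurfaces through random points.}
Let $X$ be a normal projective variety of dimension $n\geq1$, and let $L$ be a big $\mathbb Q$-line bundle with a smooth metric of curvature $\theta$. The integer $k$ is always large, and such that $kL$ is a line bundle. Let $\nu$ be a \emph{non-pluripolar} probability measure, meaning that it vanishes on pluripolar sets. We read \eqref{eq:CY} in the sense of non-pluripolar products. By \cite[Theorem~A]{BEGZ10} it has a unique solution $\varphi_\nu$ with $\sup_X\varphi_\nu=0$.

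Let $x_1,x_2,\dots$ be independent points with law $\nu$. Almost surely there is exactly one divisor $D_k=\{s_k=0\}\in|kL|$ through $x_1,\dots,x_{N-1}$. We set
\[
u_k:=\frac1k\log|s_k|^2,\qquad \sup_X|s_k|=1 .
\]
Norms in $L^1$ are taken with respect to a smooth volume form on a resolution of $X$.

\begin{theorem}\label{thm:main}
Let $\nu$ be a non-pluripolar probability measure. For each $\varepsilon>0$ there is $c>0$ such that
\[
\Prob\big(\|u_k-\varphi_\nu\|_{L^1}>\varepsilon\big)\le e^{-cN_k}
\]
for all large $k$. In particular, almost surely $\frac1k[D_k]\to\theta+\ddc\varphi_\nu$ as currents.
\end{theorem}

Thus the theorem covers every measure for which \eqref{eq:CY} is solvable. For example, if $X$ is a Calabi--Yau variety with klt singularities and $\nu$ is its canonical measure, then the limit is the singular Ricci-flat metric of \cite{EGZ09} whenever $L$ is ample. Taking expectations gives Berman's conjecture.

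\begin{corollary}\label{cor:Berman}
If $X$ is smooth, $L$ is ample and $\nu$ is a volume form, then
\[
\psi_k-\int_X\psi_k\,d\nu\longrightarrow\varphi_\nu-\int_X\varphi_\nu\,d\nu\quad\text{in }L^1(X).
\]
\end{corollary}

Theorem~\ref{thm:main} should be compared with the theorem of Shiffman--Zelditch \cite{SZ99} on Gaussian random sections. There the limiting metric is used to define the ensemble. Here only its volume form is given.

The strategy resembles one in the recent paper of Darvas--Zhang \cite{DZ26}. To prove that the analytic and divisorial delta invariants agree, they have to control a family of potentials with no convexity available. They bound the whole family from below by a single quasi-psh function, its Legendre transform. They then take an $L^1$ limit of these minorants, and carry integrals to the limit by Demailly--Koll\'ar continuity \cite{DK01}, which they extend to klt pairs.

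We work with the Bergman potentials obtained by revealing the points one at a time, as one reveals the rows of a random matrix (see e.g.\ \cite{TV10}). Each of these potentials is independent of the next point, and $u_k$ is a common minorant of all of them. This gives a lower bound for a determinant in terms of $u_k$ alone. The theorem of Berman--Boucksom \cite{BB10} turns that bound into the inequality $\MA(u)\geq\nu$ for every limit $u$ of the $u_k$. For Theorem~\ref{thm:main} we need the continuity only for truncated potentials, where it goes back to Cegrell \cite{Ce98}. The applications below require its exponential form.

\paragraph{Application to sampling at the critical density.}
A section of $kL$ cannot be recovered from fewer than $N_k$ values. We show that exactly $N_k$ random values recover it with a subexponential loss.

\begin{theorem}\label{thm:sampling}
Suppose that $X$ is smooth, $L$ is ample and $\varphi=\varphi_\nu$ is H\"older continuous. There is $a>0$ such that, for large $k$, with probability at least $1-e^{-k^a}$,
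\begin{equation}\label{eq:sampling}
\sup_X|s|^2e^{-k\varphi}\le e^{k^{1-a}}\max_{1\le i\le N_k}|s(x_i)|^2e^{-k\varphi(x_i)}
\quad\text{for all }s\in H^0(X,kL).
\end{equation}
\end{theorem}

The hypothesis holds when $\nu$ has an $L^p$ density with $p>1$ \cite{Ko08}, and also for many singular measures. The estimate \eqref{eq:sampling} bounds the least singular value of the weighted matrix $(\sigma_i(x_j))$. Leading order asymptotics of the determinant would not suffice for this, since they determine the product of the singular values only up to a factor $e^{o(kN)}$. We use instead an effective version of Demailly--Koll\'ar continuity (Proposition~\ref{prop:effDK}), which passes from $L^1$ convergence to lower bounds at all $N_k$ nodes at once. We do not know the optimal $a$, nor whether the theorem extends to singular $X$.

\paragraph{Application to polynomial interpolation.}
Let $K\subset\mathbb C^n$ be compact, and let
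\[
V_K:=\sup\{v\in\PSH(\mathbb C^n):\ v\le\log^+|z|+O(1),\ v|_K\le0\}
\]
be its extremal function. We assume that $V_K$ is H\"older continuous. This is the case for convex bodies and fat subanalytic sets, in $\mathbb R^n$ or in $\mathbb C^n$ \cite{PP86}. The equilibrium measure of $K$ is $\mu_K:=(2\ddc V_K)^n$.

Given $x_1,x_2,\dots\in K$, let $\Pi_kf$ be the polynomial of degree at most $k$ that interpolates $f$ at the first $\binom{n+k}{n}$ points. The Lebesgue constant $\Lambda_k$ is the norm of $\Pi_k$ on $C^0(K)$.

\begin{theorem}\label{thm:Lebesgue}
Let $U=\log^+|z|+O(1)$ be a H\"older continuous psh function on $\mathbb C^n$ such that $\nu:=(2\ddc U)^n$ is carried by $K$. Let $x_1,x_2,\dots$ be independent with law $\nu$. Then almost surely
\begin{equation}\label{eq:Runge}
\lim_{k\to\infty}\frac1k\log\Lambda_k=\max_KU-\min_{\Supp\nu}U ,
\end{equation}
and this number vanishes if and only if $\nu=\mu_K$.

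If $\nu=\mu_K$, there is $a>0$ such that almost surely $\Lambda_k\le e^{k^{1-a}}$ for all large $k$, and
\[
\limsup_{k\to\infty}\|f-\Pi_kf\|_{C^0(K)}^{1/k}\le 1/R
\]
for every $R>1$ and every $f$ holomorphic on $\{V_K<\log R\}$.
\end{theorem}

Equidistribution towards $\mu_K$ was known to be necessary for subexponential growth of $\Lambda_k$, by Berman--Boucksom--Witt Nystr\"om \cite{BBWN11} (see \cite{BBCL12}). Fekete points have $\Lambda_k\le N_k$, but they solve a hard optimization problem and change with $k$. Good nested sequences are known in one variable \cite{Tot23}, and on product sets by intertwining \cite{Sic62,Cal05}. Least squares approximation from independent samples is known to be stable when of order $N\log N$ points are used \cite{CM17}. Theorem~\ref{thm:Lebesgue} needs neither optimization nor oversampling. We know of no earlier proof that a general $K$ as above carries even one nested sequence with $\Lambda_k^{1/k}\to1$.

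\paragraph{Application to K\"ahler--Einstein metrics.}
Let $(X,\Delta)$ be a log Fano pair, so $(X,\Delta)$ is klt and $L:=-(K_X+\Delta)$ is an ample $\mathbb Q$-line bundle. Let $\mu$ be the adapted probability measure defined by a positively curved metric on $L$. If $D=\{s=0\}\in|kL|$ and $(X,\Delta+\frac1kD)$ is klt, then $|s|^{-2/k}\mu$ has finite mass. Its normalization $\nu_D$ depends only on $D$.

This defines a canonical Markov chain on $|kL|$: from $D$, move to the divisor through $N_k-1$ independent points with law $\nu_D$. We draw the first divisor $D_k^1$ using $\mu$, denote the subsequent ones by $D_k^2,D_k^3,\dots$, and stop if the klt condition fails.

\begin{theorem}\label{thm:KE}
Let $(X,\Delta)$ be K-stable, with K\"ahler--Einstein current $\omega_{\rm KE}$. Suppose that $j_k\to\infty$ and $\log j_k=o(N_k)$. Then almost surely $D_k^{j_k}$ is defined for all large $k$, and $\frac1k[D_k^{j_k}]\to\omega_{\rm KE}$.
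\end{theorem}

The chain is a random algebraic version of Rubinstein's Ricci iteration \cite{Rub08}, whose convergence on log Fano pairs was proved in \cite{BBEGZ19}. The main theorem of \cite{DZ26} is essential here. It shows that the iteration is defined and continuous on an $L^1$-open set, and so tolerates the errors allowed by Theorem~\ref{thm:main}.

\paragraph{Use of AI.} The proofs and the text of this paper were produced by an AI model.

\section{Pluripotential preliminaries}

Passing to a resolution of $X$ changes neither the sections of $kL$, nor the $\theta$-psh functions, nor the non-pluripolar measures. We therefore assume that $X$ is smooth, and measures on a singular model are lifted without comment. We fix a Riemannian distance and a smooth volume form $dV$ of unit mass, and we write $t_+:=\max(t,0)$.

The set $\mathcal K:=\{u\in\PSH_\theta:\sup_Xu=0\}$ is compact in $L^1$. We use Hartogs' lemma in the following form: if $u_k\to u$ in $\PSH_\theta$ and $g>u$ is continuous, then $u_k\le g$ for large $k$.

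For an usc function $g$, let $P(g)$ be its largest $\theta$-psh minorant, and put $V_\theta:=P(0)$. Let $I$ be the Monge--Amp\`ere energy, normalized by $I(V_\theta)=0$ and $I(u+c)=I(u)+c$, and let $\mathcal E^1_\theta:=\{I>-\infty\}$. It is increasing, concave, usc in $L^1$, and continuous along decreasing sequences. The measure $\MA(u)$ has mass at most $1$ and is local in the plurifine topology. We refer to \cite{BEGZ10,BBGZ13} for these facts.

For a bounded Borel function $g$ we consider the Hermitian form
\[
H_k(g)(s):=\int_X|s|^2e^{-kg}\,dV,\qquad s\in H^0(X,kL).
\]

\begin{theorem}[{\cite[Theorems~A and~B]{BB10}, \cite[Lemma~4.2]{BBGZ13}}]\label{thm:BB}
\leavevmode
\begin{enumerate}
\item[(i)] For $g,g'\in C^0(X)$,
\[
\frac1{kN}\log\frac{\det H_k(g')}{\det H_k(g)}\longrightarrow I(P(g))-I(P(g')).
\]
\item[(ii)] For $w\in\mathcal E^1_\theta$ and $\chi\in C^0(X)$, the derivative of $t\mapsto I(P(w+t\chi))$ at $t=0$ is $\int_X\chi\,\MA(w)$.
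\end{enumerate}
\end{theorem}

The Bergman function of a positive Hermitian form $G$ on $H^0(X,kL)$ is
\[
B_G(x):=\sup\{|s(x)|^2:\ G(s)\le1\}.
\]
It decreases as $G$ increases. The submean inequality on a ball of radius $1/k$ gives
\begin{equation}\label{eq:submean}
\frac1k\log B_{H_k(g)}(x)\le\sup_{B(x,1/k)}g+\frac{C\log k}{k},
\end{equation}
with $C$ independent of $g$.

Lastly, a non-pluripolar measure does not charge the base locus of a nonzero linear system. By induction, $j\le N$ independent points therefore impose $j$ independent conditions on $H^0(X,kL)$ almost surely. So $D_k$ and $\Pi_k$ are well defined.

\section{Demailly--Koll\'ar continuity for sampling measures}

We need three statements that upgrade $L^1$ convergence of potentials to convergence with respect to a singular measure.

\subsection{Adapted and non-pluripolar measures}

The first is the theorem of Darvas--Zhang. Its global form follows from the local one by adding local potentials of $\theta$ on a finite cover.

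\begin{theorem}[{\cite[Theorem~1.1]{DZ26}}]\label{thm:DZ}
Let $\mu$ be an adapted measure of a projective klt pair with effective boundary. Suppose that $u_j\to u$ in $\PSH_\theta$ and $\int e^{-u}d\mu<\infty$. Then, for all $p\geq1$ close enough to $1$, we have $e^{-pu},e^{-pu_j}\in L^1(\mu)$ for large $j$, and $e^{-pu_j}\to e^{-pu}$ in $L^1(\mu)$.
\end{theorem}

A general non-pluripolar measure has no exponential integrability, but the truncated statement survives. It is due to Cegrell \cite[Lemma~5.2]{Ce98}, and we recall his argument.

\begin{lemma}\label{lem:Cegrell}
If $\nu$ is a non-pluripolar probability measure and $u_k\to u$ in $\PSH_\theta$, then $\int(u_k+T)_+\,d\nu\to\int(u+T)_+\,d\nu$ for every $T\in\mathbb R$.
\end{lemma}

\begin{proof}
The functions $v_k:=(u_k+T)_+$ are uniformly bounded, are $\omega$-psh for a K\"ahler form $\omega\geq\theta$, and converge in $L^1$ to $v:=(u+T)_+$. Take any subsequence along which $\int v_k\,d\nu$ converges. By the Banach--Saks theorem we may assume that its Ces\`aro means converge in $L^2(\nu)$ to some $\tilde v$. A subsequence of the means then converges $\nu$-almost everywhere. These means are $\omega$-psh and tend to $v$ in $L^1$, so their upper limit equals $v$ outside a pluripolar set \cite{BT82}. Hence $\tilde v=v$ almost everywhere for $\nu$, and the limit of the integrals is $\int v\,d\nu$.
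\end{proof}

\subsection{An effective version}

By the \emph{H\"older setting} we mean that $L$ is ample, $\theta$ is K\"ahler, $dV=\MA(0)$, and $\varphi=\varphi_\nu$ is H\"older continuous with exponent $\beta\in(0,1]$. In this setting, by Dinh--Nguy\^en \cite{DN14}, there is $b>0$ such that
\begin{equation}\label{eq:DN}
\int_X|v-v'|\,d\nu\le C_A\|v-v'\|_{L^1}^b
\quad\text{for }v,v'\in\PSH_\theta\text{ with }|v|,|v'|\le A.
\end{equation}
If $u_j\to\varphi$, the Demailly--Koll\'ar theorem bounds $\int e^{p(\varphi-u_j)}dV$ for each fixed $p$ and large $j$. We need $p$ to grow at a definite rate.

\begin{proposition}\label{prop:effDK}
In the H\"older setting there are $c,C,\delta_0>0$ with the following property. Let $u\in\PSH_\theta$ satisfy $u\le\varphi$ and
\[
\int_X\min(\varphi-u,1)\,dV\le\delta,
\]
where $0<\delta\le\delta_0$. Put $p:=c\,\delta^{-\beta/(2n+1)}$. Then
\[
\int_Xe^{p(\varphi-u)}dV\le C,\qquad
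\nu\{u<\varphi-t\}\le\frac Ct\,e^{-bpt/2}\quad(0<t\le1).
\]
\end{proposition}

\begin{proof}
Put $r:=\delta^{1/(2n+1)}$, and cover $X$ by $O(r^{-2n})$ balls of radius $r$ in a fixed finite atlas. Each ball contains a point $y$ with $\min(\varphi-u,1)(y)\le Cr$. For small $\delta_0$ this means that $(\varphi-u)(y)\le Cr$.

Let $\rho$ be a local potential of $\theta$, and consider the psh function $v:=u+\rho-(u+\rho)(y)$. On $B(y,4r)$, H\"older continuity gives
\[
v+(\varphi-u)=(\varphi+\rho)-(\varphi+\rho)(y)+(\varphi-u)(y)\le Cr^\beta.
\]
Since $p=cr^{-\beta}$, for small $c$ we get $pv<1$ and $p(\varphi-u)\le1-pv$ on this ball. As $v(y)=0$, \cite[Theorem~4.4.5]{Ho90} applied after rescaling gives $\int_{B(y,2r)}e^{-pv}dV\le Cr^{2n}$. Summing over the cover proves the first estimate.

Next let $v_1:=\max(u,\varphi-t/2)$ and $v_2:=\max(u,\varphi-t)$. The difference $v_1-v_2$ takes values in $[0,t/2]$. It equals $t/2$ on $\{u<\varphi-t\}$, and vanishes outside $\{u<\varphi-t/2\}$. The latter set has volume at most $Ce^{-pt/2}$, so \eqref{eq:DN} gives the second estimate.
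\end{proof}

\section{Determinant estimates}

\subsection{Adding one point at a time}

Put $M:=N-1$. Given $f\in C^0(X)$, a bounded Borel function $g$, and points $x_1,\dots,x_M$, we introduce the Hermitian forms
\[
G_j(s)=G_j^{g,f}(s):=H_k(g)(s)+\sum_{i\le j}|s(x_i)|^2e^{-kf(x_i)},\qquad 0\le j\le M,
\]
and the quantity
\[
\Gamma_k(g,f):=\frac1{kM}\log\frac{\det G_M}{\det G_0}.
\]
The point of the next lemma is that the section $s$ may depend on all the $x_i$.

\begin{lemma}\label{lem:minorant}
For each $A>0$ there is $c>0$ with the following property. Let $|f|,|g|\le A$, let $\eta>0$, and let $x_1,\dots,x_M$ be independent with an arbitrary common law $\nu$. Outside an event of probability at most $2e^{-c\eta^2N}$, we have
\begin{equation}\label{eq:upper}
\Gamma_k(g,f)\le\int_X\frac1k\log\big(1+e^{-kf}B_{H_k(g)}\big)\,d\nu+\eta,
\end{equation}
and
\begin{equation}\label{eq:lower}
\Gamma_k(g,f)\geq\int_X\Big(\frac1k\log|s|^2-f\Big)_+d\nu-\eta
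\end{equation}
for every $s\in H^0(X,kL)$ that vanishes at $x_1,\dots,x_M$ and satisfies $|s|^2\le e^{kg}$.
\end{lemma}

\begin{proof}
Let $Y_j:=\frac1k\log(1+e^{-kf}B_{G_{j-1}})$. The formula for the determinant of a rank one perturbation gives $\det G_j=e^{kY_j(x_j)}\det G_{j-1}$. Therefore
\[
\Gamma_k(g,f)=\frac1M\sum_{j=1}^MY_j(x_j).
\]
The function $Y_j$ depends only on $x_1,\dots,x_{j-1}$, and $0\le Y_j\le Y_1\le C_A$ by \eqref{eq:submean}. So the variables $Y_j(x_j)-\int Y_j\,d\nu$ are bounded martingale differences. By the Azuma--Hoeffding inequality,
\[
\Big|\Gamma_k(g,f)-\frac1M\sum_{j=1}^M\int_XY_j\,d\nu\Big|\le\eta
\]
outside an event of probability at most $2e^{-c\eta^2N}$.

Now \eqref{eq:upper} follows from $Y_j\le Y_1$. For $s$ as in the statement, $G_j(s)=H_k(g)(s)\le1$, so $B_{G_j}\geq|s|^2$ for every $j$. Thus $Y_j\geq(\frac1k\log|s|^2-f)_+$ for every $j$, which gives \eqref{eq:lower}.
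\end{proof}

\subsection{Determinants and energy, with a rate}

For Theorem~\ref{thm:sampling} we replace Theorem~\ref{thm:BB} by two known inequalities, from \cite[(3.4)]{BF14} and \cite[Lemma~7.7]{BBGZ13}. We recall their proofs in our normalization. Write
\[
R_k(G):=\frac1{kN}\log\frac{\det G}{\det H_k(0)}.
\]

\begin{lemma}\label{lem:rate}
In the H\"older setting the following hold.
\begin{enumerate}
\item[(i)] $R_k(H_k(\varphi))\le-I(\varphi)+C/k$.
\item[(ii)] If $H_k(0)\le G\le e^{kA}H_k(0)$, then $R_k(G)\geq-I(\frac1k\log B_G)-C_A/k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $B:=B_{H_k(0)}$. By \cite{Zel98}, $B/N=1+O(1/k)$ in $C^2$.

(i) Let $(\varphi_t)_{t\in[0,1]}$ be the bounded weak geodesic from $0$ to $\varphi\le0$. It is convex and uniformly Lipschitz in $t$, so $t\dot\varphi_0\le\varphi_t\le0$. Since $tI(\varphi)=I(\varphi_t)\le\int\varphi_t\,dV$, we have $I(\varphi)\le\int\dot\varphi_0\,dV$.

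Choose $c>0$ with $c\theta+\operatorname{Ric}\theta>0$. By positivity of direct images \cite{Bern09,BP08}, the function $F(t):=R_k(H_k((1-c/k)\varphi_t))$ is concave. Moreover $F(0)=0$ and $F(t)\le R_k(H_k(t\dot\varphi_0))$. Differentiating the last expression at $t=0$ gives
\[
F(1)\le-\int_X\dot\varphi_0\,\frac BN\,dV\le-I(\varphi)+\frac Ck.
\]
Finally $R_k(H_k(\varphi))\le F(1)+C/k$, because $\varphi$ is bounded.

(ii) Take an $H_k(0)$-orthonormal basis $(\sigma_i)$ that diagonalizes $G$, and write $G(\sigma_i)=e^{k\lambda_i}$ with $0\le\lambda_i\le A$. The energy is convex along the subgeodesic $v_t:=\frac1k\log\sum_ie^{-kt\lambda_i}|\sigma_i|^2$. We have $v_0\geq0$ and $\MA(v_0)\le(1+C/k)dV$. Hence
\[
I(v_1)\geq I(v_0)-\sum_i\lambda_i\int_X\frac{|\sigma_i|^2}{B}\MA(v_0)\geq-\Big(1+\frac Ck\Big)R_k(G).
\]
Since $R_k(G)\le A$, this proves (ii).
\end{proof}

\section{Equidistribution of hypersurfaces through random points}

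For later use we allow the law of the points to depend on $k$. Theorem~\ref{thm:main} is the case $\nu_k=\nu$ of the next result, together with the Borel--Cantelli lemma.

\begin{theorem}\label{thm:varying}
Let $\nu_k,\nu$ be non-pluripolar probability measures with $\nu_k\to\nu$ in total variation, as $k\to\infty$ through some infinite set. Define $u_k$ using $N_k-1$ independent points with law $\nu_k$. For each $\varepsilon>0$ there is $c>0$ such that $\Prob(\|u_k-\varphi_\nu\|_{L^1}>\varepsilon)\le e^{-cN_k}$ for all large $k$ in this set.
\end{theorem}

\begin{proof}
Suppose not. Then along a subsequence the events $E_k:=\{\|u_k-\varphi_\nu\|_{L^1}>\varepsilon\}$ have probability $e^{-o(N)}$.

\emph{Step 1: choice of configurations.} Fix a countable dense set $\mathcal F\subset C^0(X)$, and enumerate the pairs $(g,f)$ with $g\in\mathcal F$ and $f=-T$, $T\in\mathbb N$. For fixed $m$, apply Lemma~\ref{lem:minorant} with $\eta=1/m$ to the first $m$ pairs. The exceptional events have total probability at most $2me^{-c_mN}$, so they do not cover $E_k$ when $k$ is large in our subsequence.

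Letting $m$ grow slowly with $k$, we can thus choose one configuration in each $E_k$ so that, for every pair, \eqref{eq:upper} and \eqref{eq:lower} hold for $\nu_k$ with an error $\eta\to0$. The rest of the proof is deterministic. Passing to a further subsequence, we have $u_k\to u\in\mathcal K$ with $u\neq\varphi_\nu$.

\emph{Step 2: a variational inequality.} Fix $T\in\mathbb N$. We claim that
\begin{equation}\label{eq:var}
\int_X(u+T)_+\,d\nu-\int_X(g'+T)_+\,d\nu\le I(P(g))-I(P(g'))
\end{equation}
for all continuous $g,g'$ with $g\geq u$ and $g\geq g'$. Both sides are continuous for the uniform norm, so we may assume that $g,g'\in\mathcal F$ and $g>u$.

By Hartogs' lemma, $|s_k|^2\le e^{kg}$ for large $k$, so \eqref{eq:lower} applies to $s_k$. The functions $(u_k+T)_+$ take values in $[0,T]$, so we may replace $\nu_k$ by $\nu$ at the cost of $o(1)$. Lemma~\ref{lem:Cegrell} then gives
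\[
\liminf_k\Gamma_k(g,-T)\geq\int_X(u+T)_+\,d\nu.
\]
On the other hand, \eqref{eq:upper} and \eqref{eq:submean} give
\[
\limsup_k\Gamma_k(g',-T)\le\int_X(g'+T)_+\,d\nu.
\]
Since $g\geq g'$, we have $G_M^{g,-T}\le G_M^{g',-T}$. Taking determinants,
\[
\Gamma_k(g,-T)-\Gamma_k(g',-T)\le\frac1{kM}\log\frac{\det H_k(g')}{\det H_k(g)}.
\]
Now \eqref{eq:var} follows from Theorem~\ref{thm:BB}(i), since $M/N\to1$.

\emph{Step 3: the Monge--Amp\`ere equation.} Let $w:=\max(u,V_\theta-T)\in\mathcal E^1_\theta$, and choose continuous functions $g_m\searrow w$. Let $\chi\geq0$ be continuous and let $t>0$. We apply \eqref{eq:var} to $g=g_m$ and $g'=g_m-t\chi$. As $m\to\infty$, we have $P(g_m)\searrow w$ and $P(g_m-t\chi)\searrow P(w-t\chi)$. Also $(w-t\chi+T)_+=(u-t\chi+T)_+$, because $V_\theta\le0$. Passing to the limit and dividing by $t$, we obtain
\[
\int_X\min\Big(\chi,\frac{(u+T)_+}{t}\Big)d\nu\le\frac{I(w)-I(P(w-t\chi))}{t}.
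\]
Let $t\searrow0$. Monotone convergence and Theorem~\ref{thm:BB}(ii) give
\[
\int_{\{u>-T\}}\chi\,d\nu\le\int_X\chi\,\MA(w).
\]
Thus $\MA(w)\geq\mathbf 1_{\{u>-T\}}\nu$. The functions $w$ and $u$ agree on the plurifine open set $\{u>-T\}$, so $\MA(u)\geq\mathbf 1_{\{u>-T\}}\nu$ as well.

The measure $\nu$ does not charge $\{u=-\infty\}$, so letting $T\to\infty$ yields $\MA(u)\geq\nu$. As $\MA(u)$ has mass at most $1$, equality holds. By uniqueness $u=\varphi_\nu$, which contradicts Step~1.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Berman}]
The function $\log|\det S_k|^2$ is integrable on $X^N$. For almost every $(x_1,\dots,x_{N-1})$, the section $\det S_k(x_1,\dots,x_{N-1},\cdot)$ is a nonzero multiple of $s_k$. By Fubini's theorem, $\psi_k-\int\psi_k\,d\nu$ is therefore the expectation of $u_k-\int u_k\,d\nu$. Since $\mathcal K$ is bounded in $L^1$, Theorem~\ref{thm:main} gives $\mathbb E\|u_k-\varphi_\nu\|_{L^1}\to0$, and the result follows.
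\end{proof}

\section{Sampling and Lebesgue constants}

A change of the metric on $L$ multiplies $|s|^2e^{-k\varphi}$ by a constant. So for Theorem~\ref{thm:sampling} we may work in the H\"older setting. In this section $a,c>0$ and $C$ do not depend on $k$ or on the points, and may change from line to line.

\subsection{A rate of equidistribution}

\begin{proposition}\label{prop:rate}
In the H\"older setting, let $s\ne0$ vanish at $N-1$ independent points with law $\nu$. Scale it so that $u:=\frac1k\log|s|^2$ satisfies $\sup_X(u-\varphi)=0$. Then, with probability at least $1-e^{-c\sqrt k}$,
\[
\int_X\min(\varphi-u,1)\,dV\le k^{-a}.
\]
\end{proposition}

\begin{proof}
Put $f:=\varphi-1$, $A:=\sup_X|f|$ and $r:=k^{-1/(8n)}$. Partition $X$ into $O(r^{-2n})$ Borel cells of diameter at most $r$. There are at most $\exp(Ck^{1/4}\log k)$ functions $g:X\to[-A,0]\cap r\mathbb Z$ that are constant on each cell. We apply Lemma~\ref{lem:minorant} to all of them, with $\eta=k^{-1/4}$. Since $N\geq ck$, its conclusions hold simultaneously with probability at least $1-e^{-c\sqrt k}$. We work on this event.

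Let $w:=\max(u,f)$, so that $\varphi-w=\min(\varphi-u,1)$. Let $g$ be the smallest of the above step functions with $g\geq w$, and put
\[
v:=\max\Big(w,\frac1k\log B_{H_k(g)}\Big)\in\PSH_\theta.
\]
By \eqref{eq:submean}, $w(x)\le v(x)\le\sup_{B(x,2r)}w+2r$. We claim that
\begin{equation}\label{eq:vw}
\|v-w\|_{L^1}\le C\sqrt r.
\end{equation}
Indeed, in a coordinate ball $\Omega$, let $w_\rho(x)$ be the mean of $w$ over $B(x,\rho)$. Since $w$ is $\theta$-psh and $|w|\le A$, for $|x-y|\le Cr$ we have
\[
w(y)\le w_\rho(y)+C\rho\le w_\rho(x)+C\rho+Cr/\rho.
\]
Fubini's theorem gives $\int_\Omega(w_\rho-w)\,dV\le C\rho$. Taking $\rho=\sqrt r$ proves \eqref{eq:vw}.

We now estimate $G:=G_M^{g,f}$ from both sides. The submean inequality on balls of radius $k^{-1/\beta}$ gives $\sup_X|\sigma|^2e^{-k\varphi}\le k^CH_k(\varphi)(\sigma)$ for all sections $\sigma$. As $g\geq f$, it follows that $G\le k^Ce^kH_k(\varphi)$. By Lemma~\ref{lem:rate}(i),
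\[
R_k(G)\le1-I(\varphi)+\frac{C\log k}{k}.
\]
In the other direction, $|s|^2\le e^{kg}$ and $(u-f)_+=w-\varphi+1$. So \eqref{eq:lower} and Lemma~\ref{lem:rate}(ii) give
\[
R_k(G)=R_k(H_k(g))+\frac MN\Gamma_k(g,f)\geq-I(v)+1+\int_X(w-\varphi)\,d\nu-Ck^{-1/4}.
\]
By \eqref{eq:vw} and \eqref{eq:DN}, we may replace $w$ by $v$ in the last integral, with an error $Ck^{-a}$. Comparing the two bounds, we find
\[
J:=I(\varphi)-I(v)+\int_X(v-\varphi)\,\MA(\varphi)\le Ck^{-a}.
\]

The potentials $v$ and $\varphi$ are uniformly bounded. B\l ocki's inequality \cite{Bl03} (see also \cite[Lemma~1.9]{BBEGZ19}) and the standard comparison of Aubin's functionals give
\[
\|d(v-\varphi)\|_{L^2}^2\le C\Big(\int_X(v-\varphi)(\MA(\varphi)-\MA(v))\Big)^{2^{1-n}}\le CJ^{2^{1-n}}.
\]
Put $m:=\int(\varphi-w)\,dV$. The Poincar\'e inequality and \eqref{eq:vw} now yield
\[
\|w-\varphi+m\|_{L^1}\le Ck^{-a}.
\]
It remains to bound $m$. The usc function $w-\varphi$ attains its maximum $0$ at some point. The submean inequality on the ball of radius $\rho$ about this point gives
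\[
0\le-m+C\rho^{-2n}k^{-a}+C\rho^\beta.
\]
Choosing $\rho=k^{-a/(4n)}$ bounds $m$ by a negative power of $k$.
\end{proof}

\subsection{Sampling at the critical density}

\begin{proof}[Proof of Theorem~\ref{thm:sampling}]
For $1\le i\le N$, let $s_{k,i}$ vanish at all $x_j$ with $j\le N$ and $j\neq i$. Scale it so that $u_{k,i}:=\frac1k\log|s_{k,i}|^2$ satisfies $\sup_X(u_{k,i}-\varphi)=0$.

By Proposition~\ref{prop:rate}, outside an event of probability $e^{-c\sqrt k}$, Proposition~\ref{prop:effDK} applies to $u_{k,i}$ with $p\geq k^{2\kappa}$, for some fixed $\kappa\in(0,\frac12)$. The point $x_i$ is independent of $u_{k,i}$. Taking $t=k^{-\kappa}$, we get
\[
\Prob\big(u_{k,i}(x_i)<\varphi(x_i)-k^{-\kappa}\big)\le e^{-c\sqrt k}+Ck^\kappa e^{-bk^\kappa/2}.
\]
We sum this over the $N=O(k^n)$ indices. With probability at least $1-e^{-k^{\kappa/2}}$,
\[
|s_{k,i}(x_i)|^2e^{-k\varphi(x_i)}\geq e^{-k^{1-\kappa}}\quad\text{for all }i\le N.
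\]
Every section satisfies the Lagrange formula $s=\sum_i\frac{s(x_i)}{s_{k,i}(x_i)}\,s_{k,i}$. Hence \eqref{eq:sampling} holds with the constant $N^2e^{k^{1-\kappa}}$, and we can take $a=\kappa/2$.
\end{proof}

\subsection{Polynomial interpolation}

\begin{proof}[Proof of Theorem~\ref{thm:Lebesgue}]
Take $X=\mathbb P^n$ and $L=\mathcal O(1)$ with the Fubini--Study metric. After adding a constant to $U$, we have $\varphi:=\varphi_\nu=2U-\log(1+|z|^2)$ on $\mathbb C^n$. Sections of $kL$ are polynomials $q$ of degree at most $k$, and $|s|^2e^{-k\varphi}=|q|^2e^{-2kU}$.

We first check that $\varphi$ is H\"older continuous on all of $\mathbb P^n$. If $\gamma$ is a unitary transformation close to the identity, then $\varphi\circ\gamma\le\varphi+C\|\gamma-\mathrm{id}\|^\beta$ on $K$. Since $K$ carries $\MA(\varphi)$, the domination principle \cite[Corollary~2.5]{BEGZ10} extends this inequality to $\mathbb P^n$, as needed.

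Let $\ell_{k,i}$ be the fundamental Lagrange polynomials, so that $\Lambda_k=\max_K\sum_i|\ell_{k,i}|$. By Theorem~\ref{thm:sampling} and the Borel--Cantelli lemma, almost surely
\[
|\ell_{k,i}(z)|\le\exp\big(k(U(z)-U(x_i))+\tfrac12k^{1-a}\big)
\]
for all large $k$, all $i\le N_k$ and all $z$. Hence
\begin{equation}\label{eq:Lambda}
\log\Lambda_k\le k\Big(\max_KU-\min_{\Supp\nu}U\Big)+k^{1-a}.
\end{equation}

For the lower bound, fix $i$ and let $q_k$ be the polynomial corresponding to $s_{k,i}$. By Proposition~\ref{prop:rate}, almost surely $\frac1k\log|q_k|\to U$ locally in measure. The definition of $V_K$ gives
\[
\frac1k\log|q_k|\le\frac1k\log\max_K|q_k|+V_K\quad\text{on }\mathbb C^n.
\]
The functions $U$ and $V_K$ are continuous and $V_K|_K=0$, so $\liminf_k\frac1k\log\max_K|q_k|\geq\max_KU$. Now $\ell_{k,i}=q_k/q_k(x_i)$ and $|q_k(x_i)|\le e^{kU(x_i)}$. Therefore
\[
\liminf_k\frac1k\log\Lambda_k\geq\max_KU-U(x_i).
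\]
Almost surely the $x_i$ are dense in $\Supp\nu$, and \eqref{eq:Runge} follows.

Suppose that the limit vanishes, and put $U':=U-\max_KU$. Then $U'\le V_K$ everywhere, and $U'=0=V_K$ on $\Supp\nu$. The domination principle gives $U'=V_K$, so $\nu=\mu_K$.

Conversely, let $\nu=\mu_K$. By uniqueness $U-V_K$ is constant, so the limit vanishes and \eqref{eq:Lambda} reads $\Lambda_k\le e^{k^{1-a}}$. Let $e_k(f)$ be the error of best uniform approximation to $f$ on $K$ by polynomials of degree at most $k$. Then $\|f-\Pi_kf\|_{C^0(K)}\le(1+\Lambda_k)e_k(f)$. If $f$ is holomorphic on $\{V_K<\log R\}$, the Bernstein--Walsh--Siciak theorem \cite{Sic62} gives $\limsup_ke_k(f)^{1/k}\le1/R$. This proves the last assertion.
\end{proof}

\section{A random Ricci iteration on log Fano pairs}

Let $(X,\Delta)$, $L$ and $\mu$ be as in Theorem~\ref{thm:KE}. We put
\[
\mathcal U:=\Big\{u\in\mathcal K:\int e^{-u}d\mu<\infty\Big\},\qquad
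\nu_u:=\frac{e^{-u}\mu}{\int e^{-u}d\mu},\qquad
\mathcal Ru:=\varphi_{\nu_u}.
\]
The set $\mathcal U$ contains $\mathcal K\cap\mathcal E^1_\theta$ \cite[Proposition~1.4]{BBEGZ19}. On the latter we consider the Ding functional
\[
\mathcal D(u):=-I(u)-\log\int e^{-u}d\mu.
\]
K-stability implies that the delta invariant exceeds $1$ \cite{LXZ22}. By \cite[Theorem~1.3 and Section~7]{DZ26}, it follows that $\mathcal D\geq-cI-C$ on $\mathcal K\cap\mathcal E^1_\theta$ for some $c>0$. Consequently there is a unique K\"ahler--Einstein potential $\varphi_{\rm KE}\in\mathcal K$, and it is the only minimizer of $\mathcal D$ \cite[Theorems~4.8 and~5.4]{BBEGZ19}.

\begin{lemma}\label{lem:Ricci}
In the $L^1$ topology the following hold.
\begin{enumerate}
\item[(i)] $\mathcal U$ is open in $\mathcal K$. The map $u\mapsto\nu_u$ is continuous on $\mathcal U$ in total variation. We have $\mathcal R(\mathcal U)\subset\mathcal E^1_\theta$, and both $\mathcal R$ and $\mathcal D\circ\mathcal R$ are continuous on $\mathcal U$.
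\item[(ii)] The sets $\mathcal C_t:=\{u\in\mathcal K\cap\mathcal E^1_\theta:\mathcal D(u)\le t\}$ are compact.
\item[(iii)] $\mathcal D(\mathcal Ru)<\mathcal D(u)$ for all $u\in\mathcal K\cap\mathcal E^1_\theta$ other than $\varphi_{\rm KE}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $u_j\to u\in\mathcal U$. By Theorem~\ref{thm:DZ}, $u_j\in\mathcal U$ for large $j$, and the densities of $\nu_{u_j}$ converge in $L^1(\mu)$ and are bounded in $L^p(\mu)$ for some $p>1$. In particular these measures have bounded entropy relative to $\mu$. By \cite[Theorem~2.17 and Corollary~2.19]{BBEGZ19}, weak convergence with bounded entropy implies that the potentials have finite energy, and converge in $L^1$ together with their energies. A second application of Theorem~\ref{thm:DZ} gives $\mathcal D(\mathcal Ru_j)\to\mathcal D(\mathcal Ru)$. This proves (i).

For (ii), note that $I$ is bounded below on $\mathcal C_t$ and is usc, while $u\mapsto\int e^{-u}d\mu$ is continuous on $\mathcal U$.

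Part (iii) is the monotonicity of the Ricci iteration \cite{Rub08,BBEGZ19}. With $v:=\mathcal Ru$, Jensen's inequality and the concavity of $I$ give
\[
\mathcal D(v)-\mathcal D(u)=I(u)-I(v)-\log\int e^{u-v}\MA(v)\le I(u)-I(v)-\int(u-v)\MA(v)\le0.
\]
If equality holds, then $u$ maximizes $I-\int(\cdot)\,\MA(v)$. Hence $\MA(u)=\MA(v)=\nu_u$ by \cite[Theorem~4.1]{BBGZ13}, and $u=\varphi_{\rm KE}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:KE}]
Fix $\varepsilon_0>0$ and $t_0>\mathcal D(0)$. By Lemma~\ref{lem:Ricci}(ii), there is $t_1\in(\min\mathcal D,t_0)$ such that $\mathcal C_{t_1}$ lies within distance $\varepsilon_0$ of $\varphi_{\rm KE}$.

The function $\max(\mathcal D,t_1)-\mathcal D\circ\mathcal R$ is lsc and positive on the compact set $\mathcal C_{t_0}$. So it is at least $2\eta$ there, for some $\eta>0$. By Lemma~\ref{lem:Ricci}(i) we can choose $\varepsilon\in(0,\varepsilon_0)$ so that the closed $\varepsilon$-neighborhood $\mathcal C'$ of $\mathcal C_{t_0}$ in $\mathcal K$ lies in $\mathcal U$, and so that
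\begin{equation}\label{eq:Lyapunov}
\mathcal D(\mathcal Ru)\le\max(\mathcal D(v),t_1)-\eta
\quad\text{whenever }v\in\mathcal C_{t_0},\ u\in\mathcal K,\ \|u-v\|_{L^1}\le\varepsilon.
\end{equation}

For $u\in\mathcal C'$, let $u'\in\mathcal K$ be the potential of the divisor through $N_k-1$ independent points with law $\nu_u$. We claim that there is $c>0$ such that
\begin{equation}\label{eq:onestep}
\sup_{u\in\mathcal C'}\Prob\big(\|u'-\mathcal Ru\|_{L^1}>\varepsilon\big)\le e^{-cN_k}\quad\text{for large }k.
\end{equation}
Otherwise, along a subsequence, there are $w_k\in\mathcal C'$ for which this probability is $e^{-o(N_k)}$. By compactness we may assume that $w_k\to w\in\mathcal C'$. Then $\nu_{w_k}\to\nu_w$ in total variation and $\mathcal Rw_k\to\mathcal Rw$. This contradicts Theorem~\ref{thm:varying}.

Let $u^j\in\mathcal K$ be the potential of $\frac1k[D_k^j]$. Put $u^0=v^0:=0$ and $v^j:=\mathcal Ru^{j-1}$. We apply \eqref{eq:Lyapunov} and \eqref{eq:onestep} inductively. With probability at least $1-j_ke^{-cN_k}$, for all $1\le j\le j_k$ we have
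\[
v^j\in\mathcal C_{t_0},\qquad\|u^j-v^j\|_{L^1}\le\varepsilon,\qquad
\mathcal D(v^j)\le\max(\mathcal D(v^{j-1}),t_1)-\eta.
\]
On this event the chain does not stop, and $v^j\in\mathcal C_{t_1}$ once $j\geq1+(t_0-t_1)/\eta$. Hence $\|u^{j_k}-\varphi_{\rm KE}\|_{L^1}\le2\varepsilon_0$ for large $k$. Since $\sum_kj_ke^{-cN_k}<\infty$ and $\varepsilon_0$ was arbitrary, the Borel--Cantelli lemma completes the proof.
\end{proof}

\end{document}
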